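\documentclass[10pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}

\title{Non-vanishing of almost all Hecke $L$-functions of odd type\\ to an arbitrary modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
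\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}

\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be an imaginary quadratic field and let $k$ be a positive odd integer. We prove that, among the Hecke characters of $K$ of infinity type $k$ and modulus $\fq$, the proportion whose $L$-function vanishes at the central point is $O((\log \Nm\fq)^{-A})$ for every $A$. No condition is placed on $\fq$. If $\fq$ has a large prime power factor, we save a power of $\Nm\fq$. It follows that the rank of a CM elliptic curve over ray class fields, and over its own division fields, is negligible compared with the degree. The proof shows that central values at Galois conjugate characters are uncorrelated, so it applies even when all Galois orbits are very small.
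\end{abstract}

\section{Introduction}
Let $K\subset\CC$ be an imaginary quadratic field with ring of integers $\OO$, discriminant $-D$ and class number $h$. Let $k$ be a positive odd integer. For an ideal $\fq$ of norm $\Nm\fq\ge 3$, let $\Cl_\fq$ be the ray class group modulo $\fq$. Let $\XX(\fq)$ be the set of unitary characters $\psi$ of the group of fractional ideals prime to $\fq$ such that
\[
\psi((z))=(z/|z|)^k \qquad\text{whenever } z\equiv 1 \bmod \fq .
\]
When $\XX(\fq)$ is not empty, it is a coset of the character group of $\Cl_\fq$, and so
\begin{equation}\label{eq:size}
\frac{\Nm\fq}{\log\log \Nm\fq}\ll \#\XX(\fq)=\#\Cl_\fq\ll \Nm\fq .
\end{equation}
We write $L(s,\psi)$ for the $L$-function of the primitive character inducing $\psi$. Its central point is $s=1/2$. All implied constants may depend on $K$ and $k$.

The numbers $L(1/2,\psi)$ are the central values of the newforms of weight $k+1$ with complex multiplication by $K$. For $k=1$ they control the points of CM elliptic curves over abelian extensions of $K$. Some of them vanish, since a self-dual $L$-function may have root number $-1$. The conjectures of Katz and Sarnak \cite{KS} predict that vanishing is rare:
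\begin{equation}\label{eq:conj}
\#\{\psi\in\XX(\fq): L(1/2,\psi)=0\}=o(\#\Cl_\fq),\qquad \Nm\fq\to\infty .
\end{equation}

The method of mollified moments gives a positive proportion of non-vanishing in families of this kind. For primitive Dirichlet characters to a large modulus, Iwaniec and Sarnak \cite{IS} obtained the proportion $1/3$, and Khan, Mili\'cevi\'c and Ngo \cite{KMN} obtained $5/13$ for prime moduli. The one-level density gives $1/2$ under the Generalized Riemann Hypothesis \cite{HR}. Ye and Zhuang \cite{YZ} have recently studied the corresponding problem for finite order ray class characters of $K$.

\subsection{Averaging over Galois orbits}
Because $k$ is odd, the central point is critical, and a theorem of Shimura \cite{Sh} shows that vanishing is preserved by Galois conjugation. One may therefore prove non-vanishing by evaluating an average over a Galois orbit. Rohrlich used this idea for anticyclotomic and cyclotomic twists \cite{Ro1,Ro2} and for the division towers of CM elliptic curves \cite{Ro3}; see also Greenberg \cite{Gr}. In those works the ramified primes lie in a fixed finite set.

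Chinta \cite{Ch} allowed the prime to vary, by inserting a mollifier into the Galois average. He showed that the twist of an elliptic curve over $\QQ$ by a character of large prime conductor $p$ and order at least $p^{7/8+\varepsilon}$ has non-zero central value. Pa\c{s}ol and \c{T}urca\c{s} \cite[Thm.~5]{PT} treat the twists of an arbitrary newform of even weight by a Dirichlet character of large conductor $q$, provided that its order exceeds $q^{3/4+\varepsilon}$ or that $q>\operatorname{rad}(q)^{7/2+\varepsilon}$.

These arguments need orbits whose size is a power of the conductor, and a general modulus has no such orbits. Already the exponent of $(\ZZ/n\ZZ)^\times$ can be as small as $(\log n)^{O(\log\log\log n)}$ \cite{EPS}. To our knowledge, \eqref{eq:conj} has remained open, even under the Generalized Riemann Hypothesis.

\subsection{Results}
We prove \eqref{eq:conj}, in a quantitative form.

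\begin{thm}\label{thm:all}
Let $A>0$. For every ideal $\fq$ of norm at least $3$,
\[
\#\{\psi\in\XX(\fq): L(1/2,\psi)=0\}\ll_A \frac{\Nm\fq}{(\log \Nm\fq)^A}.
\]
\end{thm}

A mild condition on the modulus gives a power saving. It holds, for example, if $\fq$ has a bounded number of distinct prime factors.

\begin{thm}\label{thm:power}
For every $\eta\in(0,1]$ there is $c>0$ with the following property. If $\fq$ is divisible by a prime power of norm at least $(\Nm\fq)^\eta$, then
\[
\#\{\psi\in\XX(\fq): L(1/2,\psi)=0\}\ll_\eta (\Nm\fq)^{1-c}.
\]
\end{thm}

Let $K(\fq)$ be the ray class field modulo $\fq$. Descent bounds the rank of a fixed elliptic curve over $K(\fq)$ by $O([K(\fq):K]\log\Nm\fq)$. For CM curves we obtain a bound that is smaller than the degree.

\begin{cor}\label{cor:rank}
Let $E/K$ be an elliptic curve with complex multiplication by $\OO$, and let $A>0$. For all $\fq$ of norm at least $3$ and all $n\ge2$,
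\[
\operatorname{rank}E(K(\fq))\ll_{E,A}\frac{[K(\fq):K]}{(\log\Nm\fq)^A},\qquad
\operatorname{rank}E(K(E[n]))\ll_{E,A}\frac{[K(E[n]):K]}{(\log n)^A}.
\]
The analytic ranks satisfy the same bounds.
\end{cor}

\subsection{Methods}
Like Chinta, we average a mollified central value over Galois conjugates. We do not evaluate this average on any single orbit. Instead we bound its variance over $\XX(\fq)$, which amounts to showing that the mollified values at $\psi$ and at a random conjugate of $\psi$ are uncorrelated. Fouvry, Kowalski and Michel \cite{FKM} studied the related correlations of $L(1/2,\chi^a)$ and $L(1/2,\chi^b)$ for fixed $a,b$ and prime modulus. Here the exponent varies and the modulus is arbitrary.

The root numbers lead to binomial exponential sums, which we estimate in \S\ref{sec:binomial} by means of a theorem of Bourgain \cite{Bo}. The rest of the problem is to show that $z$ and $z^a$ are rarely both small modulo $\fq$, and this is done in \S\ref{sec:powers}.

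If $\fq$ has only small prime factors, we pass to a suitable divisor of $\fq$ and use binomial sums again. Modulo a rational prime, such a use of binomial sums appears in \cite{BCPP}. If $\fq$ has a large prime factor, we show that a multiplicative subgroup cannot concentrate on small residues (Lemma \ref{lem:subgroup}). In $\ZZ/p\ZZ$ this follows from the work of Bourgain, Glibichuk and Konyagin \cite{BGK}. We give a short direct proof that works in $\OO/\fq$.

Shimura's theorem is essential to the argument, which therefore says nothing about even $k$ or about characters of finite order.

We write $\EE$ and $\PP$ for the average and the probability under the uniform measure on a finite set. We write $\varphi$ for Euler's function and $\tau$ for the divisor function, on integers or on ideals.

\section{Hecke characters}\label{sec:hecke}
In \S\S\ref{sec:hecke}--\ref{sec:nonvanishing} we fix an ideal $\fq$ of large norm $N$ such that $\XX=\XX(\fq)$ is not empty. Sums over ideals are restricted to ideals prime to $\fq$, and $\fa\sim\fb$ means equality in $\Cl_\fq$. The finite part of $\psi\in\XX$ is the character of $(\OO/\fq)^\times$ given by
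\[
\psi_f(z)=\psi((z))\,(z/|z|)^{-k}.
\]

\subsection{The Galois action}
The group $\Aut(\CC/K)$ acts on $\XX$, preserving conductors, by
\[
\psi^\sigma(\fa)=\sigma\bigl(\psi(\fa)\Nm\fa^{k/2}\bigr)\,\Nm\fa^{-k/2}.
\]

\begin{lem}[Shimura]\label{lem:shimura}
If $L(1/2,\psi)=0$, then $L(1/2,\psi^\sigma)=0$ for all $\sigma\in\Aut(\CC/K)$.
\end{lem}
\begin{proof}
We may assume that $\psi$ is primitive. Then $g_\psi(z)=\sum_\fa\psi(\fa)\Nm\fa^{k/2}e^{2\pi i z\Nm\fa}$ is a cuspidal newform of weight $k+1$ \cite[Thm.~4.8.2]{Mi}. We have $g_\psi^\sigma=g_{\psi^\sigma}$ and $L(1/2,\psi)=L((k+1)/2,g_\psi)$. By \cite[Thm.~1]{Sh}, if $g$ is a newform of weight $k+1$ and $1\le m\le k$ is an integer, then $L(m,g)=0$ implies $L(m,g^\sigma)=0$.
\end{proof}

Put $M=Dh\cdot N!$ and
\[
\Gamma=\{1\le a\le M:\ (a,M)=1,\ a\equiv1\bmod Dh\},
\]
which is a group under multiplication modulo $M$. For every $d\mid M$ and every integer $a_0$,
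\begin{equation}\label{eq:prob}
\PP_{a\in\Gamma}(a\equiv a_0\bmod d)\le \frac{\varphi(Dh)}{\varphi(d)}\ll\frac1{\varphi(d)}.
\end{equation}
We say that $\sigma\in\Aut(\CC)$ has \emph{exponent} $a\in\Gamma$ if it raises the $M$-th roots of unity to the power $a$. Such a $\sigma$ fixes $K$, because $K$ lies in the $D$-th cyclotomic field. The orders of $\Cl_\fq$ and $(\OO/\fq)^\times$ divide $M$. Hence, for every character $\chi$ of $\Cl_\fq$,
\begin{equation}\label{eq:action}
(\psi\chi)^\sigma=\psi^\sigma\chi^a,\qquad (\psi^\sigma)_f=\psi_f^{\,a}.
\end{equation}
Averaging over $\chi$, we obtain
\begin{equation}\label{eq:orth}
\bigl|\EE_{\psi\in\XX}\,\psi^\sigma(\fa)\overline{\psi(\fb)}\bigr|=1_{\fa^a\sim\fb}.
\end{equation}

For $Y\colon\XX\to\CC$ and $a\in\Gamma$, define the correlation
\[
\rho(Y,a)=\max_{\sigma\text{ of exponent }a}\bigl|\EE_{\psi\in\XX}\,Y(\psi^\sigma)\overline{Y(\psi)}\bigr|.
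\]
By the Cauchy--Schwarz inequality, $\rho(Y,a)\le\EE_\psi|Y(\psi)|^2$.

\begin{lem}\label{lem:variance}
Let $Z\subseteq\XX$ be stable under $\Aut(\CC/K)$. Suppose that $Y_1,Y_2\colon\XX\to\CC$ satisfy $|1+Y_1+Y_2|\le1/2$ on $Z$. Then
\[
\frac{\#Z}{\#\XX}\le 8\,\EE_{a\in\Gamma}\bigl(\rho(Y_1,a)+\rho(Y_2,a)\bigr).
\]
\end{lem}
\begin{proof}
Choose $\sigma_a$ of exponent $a$ for each $a\in\Gamma$, and put $Y_i^*(\psi)=\EE_a Y_i(\psi^{\sigma_a})$. On $Z$ we have $|1+Y_1^*+Y_2^*|\le1/2$, and therefore $8(|Y_1^*|^2+|Y_2^*|^2)\ge1$. Expanding the square and replacing $\psi^{\sigma_{a'}}$ by $\psi$ gives
\[
\EE_\psi|Y_i^*(\psi)|^2=\EE_{a,a'}\,\EE_\psi\, Y_i\bigl(\psi^{\sigma_a\sigma_{a'}^{-1}}\bigr)\overline{Y_i(\psi)}\le\EE_a\,\rho(Y_i,a),
\]
since the exponent of $\sigma_a\sigma_{a'}^{-1}$ is uniformly distributed in $\Gamma$.
\end{proof}

\subsection{\texorpdfstring{$L$}{L}-functions}
Let $\psi\in\XX$ have conductor $\fq$. By Hecke's theorem \cite[\S3.3]{Mi}, the completed function
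\[
\Lambda(s,\psi)=\bigl(\sqrt{DN}/2\pi\bigr)^{s}\,\Gamma(s+k/2)\,L(s,\psi)
\]
is entire and satisfies $\Lambda(s,\psi)=W(\psi)\Lambda(1-s,\overline\psi)$, where
\begin{equation}\label{eq:root}
W(\psi)=w_0\,\psi(\fg_0)\,\frac{G(\psi)}{\sqrt N},\qquad G(\psi)=\sum_{x\in(\OO/\fq)^\times}\psi_f(x)\lambda_\fq(x).
\end{equation}
Here $|w_0|=1$, the fractional ideal $\fg_0$ is prime to $\fq$, and $\lambda_\fq$ is a primitive additive character of $\OO/\fq$. None of these depends on $\psi$.

We use \eqref{eq:root} to define $W(\psi)$ for all $\psi\in\XX$. Replacing $\lambda_\fq(x)$ by $\lambda_\fq(ux)$, with $u$ a unit modulo $\fq$, does not change $|G(\psi)|$. Parseval's identity therefore gives $|W(\psi)|\le1$.

Let $V(y)=e^{-y}\sum_{0\le j\le(k-1)/2}y^j/j!$. For $y>0$ we have
\begin{equation}\label{eq:V}
0\le V(y)\le1,\qquad V(y)=1+O(y),\qquad V(y)\ll e^{-y/2}.
\end{equation}
If $\psi$ has conductor $\fq$, and $T,T'>0$ satisfy $TT'=DN/4\pi^2$, the approximate functional equation \cite[Thm.~5.3]{IK} reads
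\begin{equation}\label{eq:afe}
L(1/2,\psi)=\sum_\fa\frac{\psi(\fa)}{\sqrt{\Nm\fa}}V\Bigl(\frac{\Nm\fa}{T}\Bigr)+W(\psi)\sum_\fa\frac{\overline{\psi(\fa)}}{\sqrt{\Nm\fa}}V\Bigl(\frac{\Nm\fa}{T'}\Bigr).
\end{equation}

\subsection{Ideals of small norm}\label{sec:small}
The ideal $\fq$ has $O(\log N)$ prime factors. By the prime ideal theorem for ideal classes, we may fix a set $\mathcal C$ of integral representatives of the ideal classes, each prime to $\fq$ and of norm $O((\log N)^2)$. For $\fc\in\mathcal C$, let $b_\fc$ be a generator of $\fc^h$.

\begin{lem}\label{lem:distinct}
Let $\delta>0$, and let $N$ be large in terms of $\delta$. Distinct integral ideals that are prime to $\fq$ and have norm at most $N^{1-2\delta}$ have distinct classes in $\Cl_\fq$.
\end{lem}
\begin{proof}
If $\fa\sim\fb$, then for some $\fc\in\mathcal C$ we have $\fa\fc=(z)$ and $\fb\fc=(w)$ with $z\equiv w\bmod\fq$. Since $|z-w|^2\le4N^{1-2\delta}\Nm\fc<N$, it follows that $z=w$.
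\end{proof}

\section{Binomial exponential sums}\label{sec:binomial}
Let $\fr\mid\fq$, and let $\lambda_1,\lambda_2$ be additive characters of $\OO/\fr$. Their \emph{joint conductor} is the divisor $\fr'$ of $\fr$ of least norm on which both are trivial. We say that $a\in\Gamma$ is \emph{$\gamma$-good for $\fr$} if, for all $\lambda_1,\lambda_2$,
\begin{equation}\label{eq:good}
\bigl|\EE_{x\in(\OO/\fr)^\times}\lambda_1(x)\lambda_2(x^a)\bigr|\le\frac{(\Nm\fr)^{1-\gamma}}{\Nm\fr'}.
\end{equation}

\begin{proposition}\label{prop:good}
Let $\fr\mid\fq$ have norm $R\ge2$.
\begin{enumerate}
\item For every $A\ge1$ there is $\gamma=\gamma(A)\in(0,1]$ such that the proportion of $a\in\Gamma$ that are not $\gamma$-good for $\fr$ is $O_A((\log R)^{-A})$.
\item For every $\eta>0$ there is $\gamma=\gamma(\eta)\in(0,1]$ such that this proportion is $O_\eta(R^{-\gamma})$ whenever $\fr$ is divisible by a prime power of norm at least $R^\eta$.
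\end{enumerate}
\end{proposition}

\subsection{Auxiliary lemmas}
The first lemma is a special case of \cite[Thm.~1]{Bo}.

\begin{lem}[Bourgain]\label{lem:bourgain}
For every $\varepsilon>0$ there is $c>0$ with the following property. If $p$ is prime, $(a,p-1)=1$, $(a-1,p-1)<p^{1-\varepsilon}$ and $\alpha,\beta\in\FF_p^\times$, then
\[
\EE_{s\in\FF_p^\times}\,e^{2\pi i(\alpha s+\beta s^a)/p}\ll_\varepsilon p^{-c}.
\]
\end{lem}

For a prime power $\fp^e$ above the rational prime $p$, put $f=\max(1,\lfloor e/4\rfloor)$ and $m(\fp^e)=\varphi(p^f)$. Since $f\le e\le7f$,
\begin{equation}\label{eq:m}
\tfrac12(\Nm\fp^e)^{1/14}\le m(\fp^e)\le\Nm\fp^e .
\end{equation}
Given $\varepsilon\in(0,1/2]$, we call $\fp^e$ \emph{degenerate} for $a$ if $(a-1,m)\ge m^{1-\varepsilon}$, where $m=m(\fp^e)$.

\begin{lem}\label{lem:local}
There is $c=c(\varepsilon)>0$ with the following property. Suppose that $\fp^e\mid\fq$ is not degenerate for $a\in\Gamma$, and that the characters $\lambda_1,\lambda_2$ of $\OO/\fp^e$ have joint conductor $\fp^{e'}$. Then
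\[
\EE_{x\in(\OO/\fp^e)^\times}\lambda_1(x)\lambda_2(x^a)\ll_\varepsilon(\Nm\fp)^{e-e'}(\Nm\fp^e)^{-c}.
\]
\end{lem}
\begin{proof}
By \eqref{eq:m}, it suffices to prove a bound of the form $O((\Nm\fp)^{e-e'}m^{-c})$. Recall that $a$ is prime to $p$ and to $\Nm\fp-1$.
\begin{enumerate}
\item Suppose that $e'=0$, or that $e'=1<e$. Then $e-e'\ge f$, so $(\Nm\fp)^{e-e'}\ge m$ and the trivial bound suffices.

\item Suppose that $e=e'=1$. Write $\lambda_1(x)=e^{2\pi i\alpha(x)/p}$ and $\lambda_2(x^a)=e^{2\pi i\beta(x)/p}$. Replacing $x$ by $sx$, with $s\in\FF_p^\times$, turns the average into
\[
\EE_x\,\EE_s\,e^{2\pi i(\alpha(x)s+\beta(x)s^a)/p}.
\]
One of the $\lambda_i$ is non-trivial, so $\alpha(x)=\beta(x)=0$ for a proportion at most $1/p$ of the $x$. If exactly one of $\alpha(x),\beta(x)$ is zero, the inner average is $-1/(p-1)$. If neither is zero, Lemma \ref{lem:bourgain} applies.

\item Suppose that $e'\ge2$. We may average modulo $\fp^{e'}$. Write $\lambda_i(x)=\lambda(u_ix)$, where $\lambda$ is primitive modulo $\fp^{e'}$ and $u_1,u_2$ are not both in $\fp$. Put $n=\lfloor e'/2\rfloor$. Replace $x$ by $x(1+y)$ and average over $y\in\fp^{e'-n}/\fp^{e'}$. Since $(1+y)^a\equiv1+ay\bmod\fp^{e'}$, the only $x$ that survive are those with
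\[
u_1+au_2x^{a-1}\equiv0\bmod\fp^n .
\]
If there are any, then $u_1,u_2\notin\fp$, and their proportion is the reciprocal of the number of $(a-1)$-th powers in $(\OO/\fp^n)^\times$.

Put $f'=\max(1,\lfloor e'/4\rfloor)$. The image of $\ZZ$ in $\OO/\fp^n$ surjects onto $\ZZ/p^{f'}\ZZ$. The number of $(a-1)$-th powers is therefore at least
\[
\frac{\varphi(p^{f'})}{2\,(a-1,\varphi(p^{f'}))}\ge\tfrac12\,p^{f'-f}m^{\varepsilon}.
\]
This suffices, because $f-f'\le e-e'$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}
We may assume that $R$ is large. Let $R_0(a)$ be the product of the norms of the $\fp^e\parallel\fr$ that are not degenerate for $a$. By the Chinese remainder theorem and Lemma \ref{lem:local}, the left side of \eqref{eq:good} is at most
\[
C^{\omega(\fr)}\,\frac{R}{\Nm\fr'}\,R_0(a)^{-c},
\]
where $C$ and $c$ depend only on $\varepsilon$, and $\omega(\fr)$ is the number of distinct prime factors of $\fr$. We have $C^{\omega(\fr)}=R^{o(1)}$. Thus, for fixed $\eta>0$, the element $a$ is $(c\eta/2)$-good as soon as $R_0(a)\ge R^\eta$.

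By \eqref{eq:prob} and the divisor bound, with $m=m(\fp^e)$,
\begin{equation}\label{eq:degenerate}
\PP_a(\fp^e\text{ is degenerate})\ll\sum_{d\mid m,\ d\ge\sqrt m}\frac1{\varphi(d)}\ll m^{-1/3}.
\end{equation}
The second part follows by taking $\varepsilon=1/2$ and applying \eqref{eq:m} and \eqref{eq:degenerate} to the largest prime power in $\fr$.

For the first part, put $\ell=\log R$ and $\varepsilon=1/(12A)$. We show that $R_0(a)<R^{1/2}$ with probability $O(\ell^{-A})$. Give each $\fp^e\parallel\fr$ the weight $\log\Nm\fp^e$, so that the total weight is $\ell$. If $R_0(a)<R^{1/2}$, one of the following events occurs.
\begin{enumerate}
\item \emph{The degenerate $\fp^e$ with $m(\fp^e)\ge\ell^{3A}$ have weight at least $\ell/4$.} By \eqref{eq:degenerate}, their expected weight is $O(\ell^{1-A})$. Markov's inequality bounds the probability by $O(\ell^{-A})$.

\item \emph{The degenerate $\fp^e$ with $m(\fp^e)<\ell^{3A}$ have weight at least $\ell/4$.} By \eqref{eq:m}, there are $\gg\ell/\log\ell$ of them. Each gives a divisor $d=(a-1,m)$ of $a-1$ with $d<\ell^{3A}$ and $m/d\le\ell^{1/4}$. A value of $m$ arises from at most four primes $\fp$, since $p$ is either $m+1$ or the largest prime factor of $m$. Hence
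\[
\nu(a):=\#\{d<\ell^{3A}:\ d\mid(a-1,M)\}\ge\ell^{1/2}.
\]
For every fixed integer $j\ge1$, \eqref{eq:prob} gives
\[
\EE_a\,\nu(a)^j\ll\sum_{n\le\ell^{3Aj}}\frac{\tau(n)^j}{\varphi(n)}\ll_{A,j}(\log\ell)^{2^j}.
\]
Taking $j>2A$ bounds the probability by $O(\ell^{-A})$.\qed
\end{enumerate}

\section{Powers of small elements}\label{sec:powers}
Let $B(X)$ be the image in $\OO/\fq$ of $\{z\in\OO:|z|^2\le X\}$. For $b\in(\OO/\fq)^\times$ and $a=1+ht\in\Gamma$, define
\[
S_a(X,b)=\#\{z\in\OO:\ |z|^2\le X,\ (z,\fq)=1,\ z^ab^{-t}\in B(X)\}.
\]
Trivially $S_a(X,b)\ll X$. In this section we improve this by a power of $N$. We fix $\gamma\in(0,1]$ and put
\begin{equation}\label{eq:parameters}
\delta=\gamma/10,\qquad\theta=\gamma\delta/5 .
\end{equation}
From now on, implied constants may depend on $\gamma$.

\subsection{Moduli with a large prime factor}
\begin{lem}\label{lem:subgroup}
For every $\eta\in(0,1)$ there is $c>0$ with the following property. Let $\fp\mid\fq$ be prime, and let $H$ be a subgroup of $(\OO/\fq)^\times$ whose image modulo $\fp$ has at least $N^\eta$ elements. Then, for every $u\in\OO\setminus\fp$,
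\[
\PP_{x\in H}\bigl(ux\in B(N^{1-\eta})\bigr)\ll_\eta N^{-c}.
\]
\end{lem}
\begin{proof}
We may assume that $N$ is large. Put $r=\lceil1/\eta\rceil$, $Q=N^{\eta/(2r)}$ and
\[
\beta(X)=\max_{u\notin\fp}\ \PP_{x\in H}(ux\in B(X)).
\]
We claim that, for all $X\le N^{1-\eta}$ and all integers $m\ge1$,
\begin{equation}\label{eq:recursion}
\beta(X)^{2m}\le(25Q)^r\bigl(\beta(X/Q)^m+N^{-\eta}\bigr).
\end{equation}

Choose $u$ attaining $\beta(X)$. For $\mathbf x=(x_1,\dots,x_m)\in H^m$, let $H_{\mathbf x}$ be the set of $g\in H$ such that $ugx_i\in B(X)$ for all $i$. For $g\in H_{\mathbf x}$, lift $ug\mathbf x$ to a vector $v(g)\in\OO^m$ of sup norm at most $\sqrt X$.

Consider a minor of size $r+1$ of the matrix with rows $v(g)$. Modulo $\fq$, each of its columns is a multiple of the first. Subtracting these multiples shows that the minor lies in $\fq^r$. Its norm is $O_r(X^{r+1})=O_r(N^{r-\eta})$, so it is zero. Therefore the vectors $v(g)$ lie in a complex subspace of dimension at most $r$.

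By the usual volume argument, the ball of radius $\sqrt X$ in this subspace can be partitioned into at most $(1+4\sqrt Q)^{2r}\le(25Q)^r$ cells of diameter at most $\sqrt{X/Q}$, in the sup norm. If $v(g)$ and $v(g')$ lie in the same cell, then $u(g-g')x_i\in B(X/Q)$ for all $i$. The Cauchy--Schwarz inequality gives
\[
\Bigl(\frac{\#H_{\mathbf x}}{\#H}\Bigr)^2\le(25Q)^r\ \PP_{g,g'\in H}\bigl(u(g-g')x_i\in B(X/Q)\text{ for all }i\bigr).
\]

Now average over $\mathbf x\in H^m$. The mean of $\#H_{\mathbf x}/\#H$ is $\beta(X)^m$, so the mean of the left side is at least $\beta(X)^{2m}$. The mean of the probability on the right is
\[
\EE_{g,g'\in H}\Bigl[\PP_{x\in H}\bigl(u(g-g')x\in B(X/Q)\bigr)^m\Bigr].
\]
The pairs with $g\equiv g'\bmod\fp$ contribute at most $N^{-\eta}$. For the other pairs $u(g-g')\notin\fp$, so they contribute at most $\beta(X/Q)^m$. This proves \eqref{eq:recursion}.

Suppose that $\beta(X/Q)\ll N^{-c}$ for some $c>0$. Then \eqref{eq:recursion}, with $m=\lceil\eta/c\rceil$, gives $\beta(X)\ll N^{-\eta/(4m)}$. Also $\beta(X)=0$ for $X<1$. Starting from $N^{1-\eta}Q^{-\lceil2r/\eta\rceil}<1$, we reach $X=N^{1-\eta}$ in $\lceil2r/\eta\rceil$ steps.
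\end{proof}

\begin{proposition}\label{prop:large}
There is $c=c(\gamma)>0$ with the following property. If $\fq$ has a prime factor $\fp$ with $\Nm\fp\ge N^\theta$, and $N^\delta\le X\le N^{1-\delta}$, then for all $b$,
\[
\EE_{a\in\Gamma}\,S_a(X,b)\ll XN^{-c}.
\]
\end{proposition}
\begin{proof}
We have $z^ab^{-t}=zy^t$, where $y=z^hb^{-1}$. At most $N^{2\theta/3}$ elements of $(\OO/\fp)^\times$ have order less than $N^{\theta/3}$. Each of them equals $y$ for at most $h$ residue classes $z\bmod\fp$. Each class contains $O(1+X/\Nm\fp)=O(XN^{-\theta})$ elements with $|z|^2\le X$. So the $z$ for which $y\bmod\fp$ has order less than $N^{\theta/3}$ contribute $O(XN^{-\theta/3})$.

For any other $z$, let $H\le(\OO/\fq)^\times$ be generated by $y$. By \eqref{eq:prob} with $d=h\cdot\#H$, the element $y^t$ takes each value in $H$ with probability $O((\log N)/\#H)$. Lemma \ref{lem:subgroup}, with $\eta=\theta/3$ and $u=z$, gives $\PP_a(zy^t\in B(X))\ll N^{-c}\log N$. It remains to sum over $z$.
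\end{proof}

\subsection{Moduli with no large prime factor}\label{sec:smooth}
Suppose that all prime factors of $\fq$ have norm less than $N^\theta$. List them with multiplicity, beginning with those that make up a prime power factor of $\fq$ of largest norm. For $N^\delta\le X\le N^{1-\delta}$, let $\fr(X)$ be the shortest initial product of norm at least $XN^\theta$. Then
\begin{equation}\label{eq:rX}
XN^\theta\le\Nm\fr(X)\le XN^{2\theta}.
\end{equation}

\begin{proposition}\label{prop:smooth}
If $a$ is $\gamma$-good for $\fr(X)$, then $S_a(X,b)\ll XN^{-\theta}$ for all $b$.
\end{proposition}
\begin{proof}
Write $\fr=\fr(X)$ and $R=\Nm\fr$. Fix a non-negative Schwartz function $\Psi$ on $\CC$ that is at least $1$ on the unit disc and has compactly supported Fourier transform. For $x\in\OO/\fr$, put $F(x)=\sum_{z\equiv x\bmod\fr}\Psi(z/\sqrt X)$. Then
\begin{equation}\label{eq:majorant}
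S_a(X,b)\le\sum_{x\in(\OO/\fr)^\times}F(x)F(b^{-t}x^a).
\end{equation}

Let $\mathfrak d$ be the different of $K$. By Poisson summation, $F$ is a linear combination of the characters
\[
\lambda_\xi(x)=e^{2\pi i\operatorname{Tr}(\xi x)},\qquad \xi\in\fr^{-1}\mathfrak d^{-1},\quad |\xi|^2\ll1/X .
\]
There are $O(R/X)$ of them, and each coefficient is $O(X/R)$. If $\xi\ne0$ and $\lambda_\xi$ is trivial on an ideal $\fr'$, then $\xi\fr'\subseteq\mathfrak d^{-1}$, and so $\Nm\fr'\ge(D|\xi|^2)^{-1}\gg X$.

Expand both factors in \eqref{eq:majorant}. The pair of trivial characters contributes $O(X^2/R)$. Every other pair has joint conductor of norm $\gg X$, so by \eqref{eq:good} these pairs contribute $O(R^{2-\gamma}/X)$ in total. By \eqref{eq:rX} and \eqref{eq:parameters},
\[
S_a(X,b)\ll XN^{-\theta}+XN^{4\theta-\gamma\delta}\ll XN^{-\theta}.\qedhere
\]
\end{proof}

\section{Non-vanishing}\label{sec:nonvanishing}
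\subsection{Auxiliary lemmas}
We keep the parameters \eqref{eq:parameters}, so that $\delta\le1/10$. Put $T=N^{1-4\delta}$ and $T'=DN^{4\delta}/4\pi^2$. For $\psi\in\XX$, define
\[
\MM(\psi)=\sum_{\Nm\fm\le N^\delta}\frac{\mu(\fm)\psi(\fm)}{\sqrt{\Nm\fm}},\qquad
U(\psi)=\sum_{\Nm\fa\le N^{5\delta}}\frac{\psi(\fa)}{\sqrt{\Nm\fa}}V\Bigl(\frac{\Nm\fa}{T'}\Bigr),
\]
and
\[
Y_1(\psi)=\sum_{N^\delta<\Nm\fa\le N^{1-2\delta}}\frac{\kappa(\fa)\psi(\fa)}{\sqrt{\Nm\fa}},\qquad
Y_2(\psi)=W(\psi)\overline{U(\psi)}\MM(\psi),
\]
where
\[
\kappa(\fa)=\sum_{\substack{\fm\fb=\fa\\ \Nm\fm\le N^\delta,\ \Nm\fb\le N^{1-3\delta}}}\mu(\fm)V\Bigl(\frac{\Nm\fb}{T}\Bigr).
\]
Note that $|\kappa(\fa)|\le\tau(\fa)$.

\begin{lem}\label{lem:mollified}
If $\psi\in\XX$ has conductor $\fq$, then
\[
L(1/2,\psi)\MM(\psi)=1+Y_1(\psi)+Y_2(\psi)+O(N^{-2/5}).
\]
Moreover, $\rho(Y_1,a)+\rho(Y_2,a)\ll(\log N)^4$ for all $a\in\Gamma$.
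\end{lem}
\begin{proof}
By \eqref{eq:V}, we may truncate the two sums in \eqref{eq:afe} at $N^{1-3\delta}$ and $N^{5\delta}$, with error $O(N^{-2})$. We then multiply by $\MM(\psi)$. For $\Nm\fa\le N^\delta$, M\"obius inversion and \eqref{eq:V} give $\kappa(\fa)=1_{\fa=\OO}+O(\tau(\fa)N^\delta/T)$. These terms contribute $1+O(N^{6\delta-1})$, which proves the first assertion.

We have $|Y_2|\le|U\MM|$. Both $Y_1$ and $U\MM$ are Dirichlet polynomials of length at most $N^{1-2\delta}$, with coefficients bounded by $\tau(\fa)/\sqrt{\Nm\fa}$. By Lemma \ref{lem:distinct} and orthogonality, their mean squares are at most $\sum_{\Nm\fa\le N}\tau(\fa)^2/\Nm\fa\ll(\log N)^4$.
\end{proof}

\begin{lem}\label{lem:dual}
If $a$ is $\gamma$-good for $\fq$, then $\rho(Y_2,a)\ll N^{-4\delta}$.
\end{lem}
\begin{proof}
By \eqref{eq:root}, $Y_2(\psi)$ is a linear combination of terms $\psi(\fg)G(\psi)/\sqrt N$, where $\fg$ is a fractional ideal prime to $\fq$. The coefficients do not depend on $\psi$, and their absolute values have sum $O(N^{3\delta})$. Since $\gamma=10\delta$, it suffices to prove that
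\begin{equation}\label{eq:gauss}
\EE_\psi\ \psi^\sigma(\fg)G(\psi^\sigma)\,\overline{\psi(\fg')G(\psi)}\ll N^{1-\gamma}
\end{equation}
for all $\fg,\fg'$ and all $\sigma$ of exponent $a$.

Fix $\psi_0\in\XX$ and write $\psi=\psi_0\chi$. Open the two Gauss sums, with variables $x$ and $y$. By \eqref{eq:action}, the average over $\chi$ imposes the condition $(y)\fg'\sim(x)^a\fg^a$. This says that $y=vx^a$, where $v$ lies above the class of $\fg^a\fg'^{-1}$ under the map $(\OO/\fq)^\times\to\Cl_\fq$. There are at most $\#\OO^\times\le6$ such $v$.

For each of them, $\psi_{0,f}(x)^a\,\overline{\psi_{0,f}(vx^a)}=\overline{\psi_{0,f}(v)}$ does not depend on $x$. Hence the left side of \eqref{eq:gauss} has absolute value at most
\[
6\max_v\Bigl|\sum_{x\in(\OO/\fq)^\times}\lambda_\fq(x)\lambda_\fq(-vx^a)\Bigr|.
\]
The joint conductor here is $\fq$, so \eqref{eq:gauss} follows from \eqref{eq:good}.
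\end{proof}

\begin{lem}\label{lem:direct}
There is a set $\mathcal S\subset[N^\delta,N^{1-\delta}]$ of size $O(\log N)$ such that, for all $a\in\Gamma$ and $\varepsilon>0$,
\[
\rho(Y_1,a)\ll_\varepsilon N^\varepsilon\sum_{X\in\mathcal S}\sum_{\fc\in\mathcal C}\Bigl(\frac{S_a(X,b_\fc)}{X}\Bigr)^{1/2}.
\]
\end{lem}
\begin{proof}
By \eqref{eq:orth} and the divisor bound,
\[
\rho(Y_1,a)\ll N^{\varepsilon/2}\sum_{\fa^a\sim\fb}(\Nm\fa\,\Nm\fb)^{-1/2},
\]
where both norms lie in $(N^\delta,N^{1-2\delta}]$. Split the sum into ranges $X_1/2<\Nm\fa\le X_1$ and $X_2/2<\Nm\fb\le X_2$, where $X_1,X_2>N^\delta$ have the form $2^{-j}N^{1-2\delta}$. Let $P$ be the number of pairs in one such range. By Lemma \ref{lem:distinct}, each of $\fa,\fb$ determines the other, so
\begin{equation}\label{eq:P1}
P\ll\min(X_1,X_2).
\end{equation}

Put $X=\max(X_1,X_2)\cdot\max_{\fc\in\mathcal C}\Nm\fc$, and let $\mathcal S$ be the set of these numbers. Given a pair $(\fa,\fb)$, choose $\fc\in\mathcal C$ such that $\fa\fc=(z)$ is principal. Writing $a=1+ht$, we have
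\[
\fb\fc\sim\fa^a\fc=(z)^a\fc^{-ht}=(z^ab_\fc^{-t}).
\]
Thus $\fb\fc$ has a generator $w\equiv z^ab_\fc^{-t}\bmod\fq$. Since $|z|^2,|w|^2\le X$, we obtain
\begin{equation}\label{eq:P2}
P\le\sum_{\fc\in\mathcal C}S_a(X,b_\fc).
\end{equation}
The geometric mean of \eqref{eq:P1} and \eqref{eq:P2} gives
\[
\frac{P}{\sqrt{X_1X_2}}\ll(\log N)\sum_{\fc\in\mathcal C}\Bigl(\frac{S_a(X,b_\fc)}{X}\Bigr)^{1/2}.
\]
Summing over $X_1$ and $X_2$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}\label{sec:proofall}
Let $A\ge1$, and take $\gamma$ from the first part of Proposition \ref{prop:good}. Let $Z$ be the set of $\psi\in\XX$ of conductor exactly $\fq$ with $L(1/2,\psi)=0$. By Lemmas \ref{lem:shimura} and \ref{lem:mollified}, we may apply Lemma \ref{lem:variance} to $Z$, $Y_1$ and $Y_2$.

Let $\Gamma_0$ be the set of $a\in\Gamma$ that are not $\gamma$-good for $\fq$. If all prime factors of $\fq$ have norm less than $N^\theta$, add to $\Gamma_0$ the $a$ that are not $\gamma$-good for some $\fr(X)$ with $X\in\mathcal S$.

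For $a\in\Gamma_0$, both correlations are $O((\log N)^4)$ by Lemma \ref{lem:mollified}. For the other $a$, Lemma \ref{lem:dual} bounds $\rho(Y_2,a)$. To bound the contribution of $\rho(Y_1,a)$, we start from Lemma \ref{lem:direct}. If $\fq$ has a prime factor of norm at least $N^\theta$, we apply the Cauchy--Schwarz inequality in $a$ and Proposition \ref{prop:large}. Otherwise we apply Proposition \ref{prop:smooth}. In either case, for some $c=c(\gamma)>0$,
\begin{equation}\label{eq:final}
\frac{\#Z}{\#\XX}\ll\frac{\#\Gamma_0}{\#\Gamma}(\log N)^4+N^{-c}.
\end{equation}

The definition of $\Gamma_0$ involves $O(\log N)$ ideals, all of norm at least $N^\delta$. Proposition \ref{prop:good} therefore gives $\#\Gamma_0/\#\Gamma\ll(\log N)^{1-A}$. Hence $\#Z\ll N(\log N)^{5-A}$.

It remains to sum over the conductors $\ff\mid\fq$. Those with $\Nm\ff\le N^{1/3}$ account for $O(N^{2/3})$ characters. To the others we apply the bound just proved, with $\ff$ in place of $\fq$. Since $\sum_{\ff\mid\fq}\Nm\ff\ll N\log N$, they contribute $O(N(\log N)^{6-A})$. As $A$ is arbitrary, the theorem follows.\qed

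\subsection{Proof of Theorem \ref{thm:power}}
Take $\gamma$ from the second part of Proposition \ref{prop:good}, and define $Z$ and $\Gamma_0$ as in \S\ref{sec:proofall}. The bound \eqref{eq:final} holds as before.

By the ordering chosen in \S\ref{sec:smooth}, each $\fr(X)$ is either a prime power or a multiple of a prime power of norm at least $N^\eta$. So the proposition applies to $\fq$ and to every $\fr(X)$, and it gives $\#\Gamma_0/\#\Gamma\ll N^{-\gamma\delta}\log N$. Hence $\#Z\ll N^{1-c}$ for some $c=c(\eta)>0$.

The conductors $\ff\mid\fq$ with $\Nm\ff\le N^{1-\eta/2}$ account for $O(N^{1-\eta/3})$ characters, by the divisor bound. Every other $\ff$ is divisible by a prime power of norm at least $N^{\eta/2}$. We apply the bound just proved to $\ff$, with $\eta/2$ in place of $\eta$, and use the divisor bound again.\qed

\section{Elliptic curves with complex multiplication}
We now prove Corollary \ref{cor:rank}. Take $k=1$, and let implied constants depend on $E$. By Deuring's theorem, there are an ideal $\ff_E$ and a character $\psi_E\in\XX(\ff_E)$ such that, for every finite abelian extension $F/K$,
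\begin{equation}\label{eq:deuring}
L(E/F,s+1/2)=\prod_{\chi}L(s,\psi_E\chi)\,L(s,\overline{\psi_E}\chi),
\end{equation}
where $\chi$ runs over the characters of $\mathrm{Gal}(F/K)$.

Let $F=K(\fq)$ and $N=\Nm\fq$. Call $\chi$ \emph{exceptional} if $L(1/2,\psi_E\chi)L(1/2,\psi_E\overline\chi)=0$. Theorem \ref{thm:all}, applied with modulus $\fq\ff_E$, shows that there are $O(N(\log N)^{-A})$ exceptional characters, for every $A$. Only these contribute to the order of vanishing of \eqref{eq:deuring} at $s=1/2$. Each contributes $O(\log N)$ \cite[Prop.~5.7]{IK}. So the analytic rank is $O(N(\log N)^{1-A})$.

For the algebraic rank we use Rubin's refinement of the Coates--Wiles theorem \cite{Ru1}; see also \cite[\S11]{Ru2}. It shows that a character which is not exceptional does not occur in $E(F)\otimes_\ZZ\CC$. It remains to bound the multiplicity of an exceptional $\chi$.

Let $d$ be the order of $\chi$, let $F_\chi/K$ be the cyclic extension that it cuts out, and put $F'=F_\chi(E[2])$. Then $[F':\QQ]\le12d$. By the conductor--discriminant formula, the absolute discriminant $\Delta$ of $F'$ satisfies $\log\Delta\ll d\log N$. Minkowski's bound gives
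\[
\#\Cl(F')\le\Delta\cdot\zeta(2)^{[F':\QQ]}.
\]
Let $\Sigma$ be the set of places of $F'$ that are archimedean or lie above $2$ or above a prime of bad reduction of $E$. It has $O(d)$ elements. Complete $2$-descent \cite[Prop.~X.1.4]{Si} gives
\[
\operatorname{rank}E(F_\chi)\le2\bigl(\#\Sigma+\dim_{\FF_2}\Cl(F')[2]\bigr)\ll d\log N .
\]

The $\varphi(d)$ conjugates of $\chi$ occur with equal multiplicity, because $E(F_\chi)\otimes\QQ$ is a rational representation. This multiplicity is therefore $O(d(\log N)/\varphi(d))=O((\log N)^2)$. It follows that $\operatorname{rank}E(F)\ll N(\log N)^{2-A}$. Since $[F:K]=\#\Cl_\fq\gg N/\log\log N$ and $A$ is arbitrary, both bounds over $K(\fq)$ follow.

Finally, the theory of complex multiplication gives $K(n\OO)\subseteq K(E[n])\subseteq K(n\ff_E)$, and the degree $[K(n\ff_E):K(n\OO)]$ is bounded. Neither rank increases on passing to a subfield; for the analytic rank this follows from \eqref{eq:deuring}. This proves the bounds over $K(E[n])$.\qed

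\end{document}
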